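\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\vm}{\bm m}
\newcommand{\vmu}{\bm\mu}
\newcommand{\vx}{\bm x}
\newcommand{\pmat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Reg}{Reg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
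\allowdisplaybreaks

\title{Coupled Eisenstein Series and Regulators of Flach Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bringmann and Nazaroglu recently constructed Eisenstein series that are mock modular of depth two. Their Fourier coefficients are infinite sums of Hurwitz class numbers weighted by square roots. In this paper, we determine the arithmetic meaning of these coefficients. Modulo $\Q$, they are transcendental regulators of Flach elements in $K_1$ of a product of modular curves, evaluated on fixed holomorphic cusp forms of weight three. A generating series of such regulators is therefore mock modular of depth two. The proof rests on a trace formula for iterated Eichler integrals. We deduce that the simplest coupled Eisenstein series is, modulo $\Q$, a first order deformation of the CM eigenform $\eta(4\tau)^6$. We also give a finite formula for the rank three Vafa--Witten invariants of $\PP^2$ in terms of binary Hermitian forms. This is an analogue of Klyachko's class number formula and answers a question of Manschot.
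\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The Fourier coefficients of Eisenstein series usually measure something arithmetic. For mock modular forms the basic example is Zagier's series of weight $\frac32$ \cite{Zag}, whose coefficients are the Hurwitz class numbers $H(n)$. Its vector-valued version, for odd, square-free $m\in\N$ and $\mu\in\Z/2m\Z$, is\footnote{Throughout, $q:=e^{2\pi i\tau}$, $v:=\im(\tau)$, and $\sigma_1$ is the sum of divisors. We set $H(0):=-\frac1{12}$, and $H(x):=0$ if $x>0$ and $-x$ is not an integer congruent to $0$ or $1$ modulo $4$.}
\[
f_{m,\mu}(\tau):=-\frac{12}{\sigma_1(m)}\sum_{\substack{n\in\Z-\frac{\mu^2}{4m}\\ n\ge0}}\ \sum_{d\mid m}d\,H\Big(\frac{4mn}{d^2}\Big)q^n .
\]
Its modular completion is (see \cite[Section 3]{BN})
\begin{equation}\label{eq:fhat}
\widehat f_{m,\mu}(\tau)=f_{m,\mu}(\tau)-\frac{3\sqrt m}{\sqrt2\pi\sigma_1(m)}\sum_{r\in\Z}\theta_{m,\mu}(r)\,q^{-\frac{r^2}{4m}}\int_{2v}^\infty e^{-\frac{\pi r^2x}{2m}}x^{-\frac32}dx .
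\end{equation}
Here $\theta_{m,\mu}(r)$ is the number of $d\mid m$ with $r\equiv\xi_{d,m}\mu\pmod{2m}$, where $\xi_{d,m}$ is $-1$ modulo $2d$ and $1$ modulo $\frac{2m}d$. We set $\theta_{m,\mu}(r):=0$ for $r\notin\Z$.

Mock modular forms of higher depth first arose from indefinite theta functions. Bringmann and Nazaroglu \cite[Theorem 1.1]{BN} found an Eisenstein series construction in depth two. They coupled the series defining $\widehat f_{m_1,\mu_1}$ and $\widehat f_{m_2,\mu_2}$ through an arctangent and continued the result analytically. This gives a depth two mock modular form of weight three,
\[
H_{\vm,\vmu}(\tau)=\sum_{n\in\Z^{>0}_{\vm,\vmu}}\big(A_{\vm,\vmu}(n)-A_{\vm',\vmu'}(n)\big)q^n .
\]
Here $\vm:=(m_1,m_2)$, $\vmu:=(\mu_1,\mu_2)$, a prime swaps the two entries, $\Z^{>0}_{\vm,\vmu}$ is the set of positive elements of $\Z-\frac{\mu_1^2}{4m_1}-\frac{\mu_2^2}{4m_2}$, and
\begin{align}\label{eq:A}
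A_{\vm,\vmu}(n)&:=\frac{18}{\sigma_1(m_1)\sigma_1(m_2)}\sum_{r\in\Z}\theta_{m_1,\mu_1}(r)W_{m_1n}(r)\sum_{d\mid m_2}d\,H\Big(\frac{m_2(r^2+4m_1n)}{m_1d^2}\Big),\\
W_\nu(t)&:=\frac{\big(\sqrt{t^2+4\nu}-|t|\big)^2}{\sqrt{t^2+4\nu}}.\notag
\end{align}
For $\vm=(1,3)$, certain combinations of these infinite sums are rational, because they are matched in \cite{BN} with Vafa--Witten invariants. The question we answer is what the numbers \eqref{eq:A} are in general. They turn out to be regulators of higher Chow cycles, which we now describe in classical terms.

Let $\Gamma:=\SL_2(\Z)$ and let $\M_\nu$ be the set of integral $2\times2$ matrices of determinant $\nu$. Let $\mathcal S$ be the space of weight three cusp forms of all congruence levels. The group $\GL_2^+(\Q)$ acts on it by $(g|\sigma)(z):=\det(\sigma)^2j(\sigma,z)^{-3}g(\sigma z)$, where $j(\pmat{a&b\\c&d},z):=cz+d$. Pairs of matrices then act on $\mathcal S\otimes\mathcal S$. We call $\Omega\in\mathcal S\otimes\mathcal S$ \emph{admissible} if
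\begin{equation}\label{eq:adm}
\re\int_{x_2}^{y_2}\!\!\int_{x_1}^{y_1}\Omega(z_1,z_2)P_1(z_1)P_2(z_2)\,dz_1dz_2\in\Q
\end{equation}
for all cusps $x_j,y_j\in\PP^1(\Q)$ and all $P_j\in\Q[z]$ of degree at most one. We are interested in the iterated Eichler integrals
\[
I_\Omega(x,y):=\int_x^y\!\!\int_x^{z_2}\Omega(z_1,z_2)(z_1-z_2)\,dz_1dz_2 .
\]

Let $U$ be a modular unit and let $\Omega$ be admissible. Choose a congruence subgroup $\Gamma'\subset\Gamma$ that fixes $U$ and, acting diagonally, $\Omega$. On the modular curve $X_{\Gamma'}$, the preimage under $U$ of the ray from $0$ to $\infty$ is a chain whose boundary lies in the cusps. We write its relative homology class in modular symbols as $\gamma_U=\sum_jn_j\{x_j,y_j\}$ and set
\begin{equation}\label{eq:reg}
\reg(U,\Omega):=\frac1{[\Gamma:\pm\Gamma']}\sum_jn_j\re I_\Omega(x_j,y_j)\in\R/\Q .
\end{equation}
This is independent of all choices (see Lemma~\ref{lem:reg}). The triangles of integration form a membrane in $X_{\Gamma'}\times X_{\Gamma'}$ whose boundary, away from the cuspidal divisors, is $\gamma_U$ on the diagonal. So \eqref{eq:reg} is the real part of the membrane integral of Beilinson and Levine \cite{Bei,Lev}, known as the \emph{transcendental regulator} \cite{CDKL}, for the higher Chow cycle given by $U$ on the diagonal.\footnote{The factor $z_1-z_2$ is the Weil pairing on the weight three local system. We take \eqref{eq:reg} as the definition, and no result on motivic cohomology enters our proofs. Iterated integrals were used to compute regulators on $K_1$ by Colombo \cite{Col}.}

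The elements of Flach \cite{Fla} and Mildenhall \cite{Mil} consist of the Hecke correspondence of degree $\nu$, with branches $z\mapsto(z,\sigma z)$ for $\sigma\in\Gamma\backslash\M_\nu$, together with the units
\[
U_\sigma(z):=j(\sigma,z)^{-12}\frac{\Delta(\sigma z)}{\Delta(z)},\qquad \Delta:=\eta^{24}.
\]
We evaluate them on the following cusp forms. For $M=\pmat{a&b\\c&d}$ let
\[
B_M(z_1,z_2):=cz_1z_2+dz_1-az_2-b\qquad\text{and}\qquad Q_M(X,Y):=cX^2+(d-a)XY-bY^2 .
\]
We call a function on integral matrices \emph{periodic} if it only depends on the matrix modulo some $N\in\N$. For a periodic, $\Q$-valued function $\phi$ we define
\[
\omega_{\phi,\sigma}(z_1,z_2):=\frac8{\pi i}\sum_{\delta\in\M_{-1}}\frac{\phi(\delta\sigma)}{B_\delta(z_1,z_2)^3}\qquad\text{and}\qquad
\Reg_\phi(\nu):=\sum_{\sigma\in\Gamma\backslash\M_\nu}\reg\big(U_\sigma,\omega_{\phi,\sigma}|(1,\sigma)\big).
\]
The form $\omega_{\phi,\sigma}$ is a combination of translates of the Bergman kernel of $S_3(\Gamma(N))$, and it is admissible by Lemma~\ref{lem:adm}. It only depends on $\sigma$ modulo $N$, so finitely many fixed cusp forms serve for all $\nu$.

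Finally, let $D<0$ be the discriminant of $\Q(\sqrt{-m_1m_2})$ and let $\chi_D$ be its genus character (see Section~\ref{sec:genus}). With the integer $\kappa:=2\sqrt{|D|m_2/m_1}$, we put
\[
\phi_{\vm,\vmu}(M):=\frac{3}{4\kappa H(|D|)\sigma_1(m_1)\sigma_1(m_2)}\,\theta_{m_1,\mu_1}\Big(\frac{\tr M}\kappa\Big)\sum_{d\mid m_2}d\,\chi_D\Big(\frac{Q_M}{2d}\Big).
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Let $m_1,m_2\in\N$ be odd and square-free, and let $\mu_j\in\Z/2m_j\Z$. For every $n\in\Z^{>0}_{\vm,\vmu}$ we have
\[
A_{\vm,\vmu}(n)\equiv\Reg_{\phi_{\vm,\vmu}}(4|D|m_2n)\pmod\Q .
\]
In particular, the generating series of regulators
\[
\sum_{n\in\Z^{>0}_{\vm,\vmu}}\Big(\Reg_{\phi_{\vm,\vmu}}(4|D|m_2n)-\Reg_{\phi_{\vm',\vmu'}}(4|D|m_1n)\Big)q^n
\]
is the reduction modulo $\Q$ of the depth two mock modular form $H_{\vm,\vmu}$.
\end{thm}

The regulator of a Beilinson--Flach element is well understood on classes that are holomorphic in one variable and antiholomorphic in the other. There it gives special values of Rankin--Selberg $L$-functions \cite{Bei,BC}. On holomorphic classes, regulators have mostly been studied in families, through inhomogeneous Picard--Fuchs equations \cite{CDKL}. Other links between higher Chow cycles and modular forms appear in \cite{Ma,Sre}. We know of no earlier formula that identifies transcendental regulators of Flach elements with Fourier coefficients.

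Theorem~\ref{thm:main} can be compared with the theorem of Kudla, Rapoport, and Yang \cite{KRY} on the derivative of a weight one Eisenstein series. Its positive Fourier coefficients are arithmetic degrees. Each is a multiple of a single $\log p$, and it vanishes if more than one prime obstructs a certain norm equation. The same pattern appears in depth two. For $k\equiv3\pmod4$, the coefficient of $q^{k/4}$ in $H_{(1,1),(0,1)}$ is
\begin{equation}\label{eq:beta}
\beta(k):=18\sum_{r\in\Z}(-1)^rH(k+r^2)\frac{\big(\sqrt{k+r^2}-|r|\big)^2}{\sqrt{k+r^2}} .
\end{equation}
We set $\beta(k):=0$ for all other $k$, and we write $\eta(4\tau)^6=:\sum_{k\ge1}\lambda(k)q^k$.

\begin{cor}\label{cor:gauss}
In the ring $\Q\oplus\varepsilon\,\R/\Q$ with $\varepsilon^2=0$, the elements $\lambda(k)+\varepsilon\beta(k)$ satisfy the Hecke relations of weight three and character $\left(\frac{-4}{\cdot}\right)$. Consequently,
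\begin{equation}\label{eq:factor}
\beta(k)\equiv\sum_{\substack{p\mid k\ \mathrm{prime}\\ p\equiv3\ (\mathrm{mod}\ 4)}}\frac{\ord_p(k)+1}2\,\lambda\Big(\frac kp\Big)\beta(p)\pmod\Q .
\end{equation}
In particular, $\beta(k)$ is rational if more than one prime $p\equiv3\pmod 4$ divides $k$ to odd order.
\end{cor}

The numbers $\beta(p)$, which take the place of $\log p$, are iterated integrals of $\eta^6$. For example, with $\|\eta^6\|^2:=\int_{\Gamma\backslash\HH}|\eta(x+iy)|^{12}y\,dxdy$, we have
\begin{equation}\label{eq:beta3}
\beta(3)\equiv-\frac{27}{\|\eta^6\|^2}\int_0^\infty\!\!\int_0^{y_2}\eta(iy_1)^6\eta(3iy_2)^6(y_2-y_1)\,dy_1dy_2\pmod\Q .
\end{equation}
We do not prove that any of these numbers is irrational.

We next turn to the example that motivated \cite{BN}. The $\mathrm U(3)$ Vafa--Witten invariants of $\PP^2$ have the generating functions $h_{3,\mu}/\eta^9$ with $\mu\in\Z/3\Z$, where $h_{3,\mu}$ is mock modular of depth two \cite{Man}. In rank two, the corresponding numerator generates the numbers $3H(n)$, which goes back to Klyachko \cite{Kly}. In rank three there are formulas by toric localization \cite{Koo,Wei}, by generalized Appell functions \cite{Man}, and by the infinite sums \eqref{eq:A} \cite[Corollary 1.2]{BN}. Let $\Theta^{[E_6]}_\mu$ denote the theta functions of $E_6$ and its cosets in the dual lattice. Manschot \cite[Section 2.1]{Man} observed that
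\[
F:=\tfrac1{81}\Theta^{[E_6]}_0-\tfrac19h_{3,0}=q+3q^2+7q^3+7q^4+18q^5+14q^6+23q^7+30q^8+\dots
\]
seems to have integer coefficients. He asked why this holds and whether they have an arithmetic interpretation. To state the answer, let $e_1$ and $e_2$ be the first two elementary symmetric polynomials, and let $z(\vx)$ be the number of vanishing entries of $\vx$.

\begin{thm}\label{thm:VW}
For $\mu\in\Z/3\Z$ we have
\[
h_{3,\mu}(\tau)=\frac19\Theta^{[E_6]}_\mu(\tau)-\frac94\sum_\pm\sum_{\substack{\vx\in(\Z\pm\frac\mu3)^4\\ x_j\ge0,\ e_2(\vx)>0}}\frac{e_1(\vx)}{(z(\vx)+1)!}\,q^{e_2(\vx)} .
\]
In particular, $F$ has positive integer coefficients, and
\begin{equation}\label{eq:F}
F=\sum_{\vx\in\N^2}x_1q^{e_2(\vx)}+3\sum_{\vx\in\N^3}x_1q^{e_2(\vx)}+2\sum_{\vx\in\N^4}x_1q^{e_2(\vx)} .
\end{equation}
\end{thm}

Note that $e_2(\vx)$ is the determinant of $x_1|X|^2+x_2|Y|^2+x_3|X+Y|^2+x_4|X+e^{\pi i/3}Y|^2$, and that the conditions $x_j\ge0$ describe Voronoi reduction over the Eisenstein integers. So the reduced binary quadratic forms of rank two are replaced by reduced binary Hermitian forms, counted with a linear weight.

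The paper is organized as follows. Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:trace}, we prove the trace formula for iterated integrals. In Section~\ref{sec:flach}, we apply it to Flach elements and prove Theorem~\ref{thm:main}. Corollary~\ref{cor:gauss} is deduced in Section~\ref{sec:gauss}. Section~\ref{sec:VW}, which is independent of Sections~\ref{sec:trace}--\ref{sec:gauss}, contains the proof of Theorem~\ref{thm:VW}. An appendix compares that theorem with known coefficients.

\section*{Notation List}
\begin{itemize}
\item $\equiv$: between real numbers, congruence modulo $\Q$. Note that $\R/\Q$ is a $\Q$-vector space.
\item $C_Q$: the oriented geodesic of an indefinite binary quadratic form $Q$, see Section~\ref{sec:genus}.
\item $\mathcal E:=\re(E_2^*(z)dz)$, where $E_2^*(z):=E_2(z)-\frac3{\pi\im(z)}$.
\item $\epsilon:=\pmat{-1&0\\0&1}$.
\item $\iota_M(x,y)$: the crossing number defined in \eqref{eq:iota}.
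\item $\M^*_{-\nu}$: the set of $M\in\M_{-\nu}$ such that $(\tr M)^2+4\nu$, the discriminant of $Q_M$, is not a square.
\item $\Omega_{\phi,\nu}$: the kernel function defined in \eqref{eq:Omega}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Periods of weight three cusp forms}
Let $N\ge3$, and let $\langle g,h\rangle:=\int_{\Gamma(N)\backslash\HH}g\bar h\,y\,dxdy$ be the Petersson product on $S_3(\Gamma(N))$. The Bergman kernel of this space is
\begin{equation}\label{eq:bergman}
\frac4{\pi i}\sum_{\gamma\in\Gamma(N)}\frac1{j(\gamma,z_1)^3(\gamma z_1+z_2)^3}=\sum_gg(z_1)\overline{g(-\bar z_2)},
\end{equation}
where $g$ runs through an orthonormal basis. The series converges absolutely and locally uniformly.

By a \emph{period functional} we mean a map $g\mapsto\int_x^yg(z)P(z)dz$, with cusps $x,y$ and $P\in\Q[z]$ of degree at most one. Let $S_\Q$ be the set of $g\in S_3(\Gamma(N))$ on which every period functional has rational real part.

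\begin{thm}[Eichler--Shimura, Manin--Drinfeld]\label{thm:ES}
We have $S_\Q\otimes_\Q\R=S_3(\Gamma(N))$, and $\re\langle g,h\rangle\in\Q$ for $g,h\in S_\Q$.
\end{thm}

Indeed, taking real parts of periods identifies $S_3(\Gamma(N))$ with the parabolic cohomology of $\Gamma(N)$ with coefficients in $\R^2$, and $\re\langle\cdot,\cdot\rangle$ with a rational multiple of the cup product \cite[Chapter 8]{Shi}. By the Manin--Drinfeld theorem (see \cite{Elk}), $S_\Q$ corresponds to the rational classes.\footnote{For a prime $\ell\equiv1\pmod N$, the operator $T_\ell-1-\ell^2$ is invertible on $S_3(\Gamma(N))$ and kills the boundary of every modular symbol. So every period functional is a rational combination of integrals over closed cycles.}

\subsection{Genus characters and cycle integrals}\label{sec:genus}
Let $D<0$ be a fundamental discriminant, and let $Q=[a,b,c]$ be a rational binary quadratic form. Suppose that $Q$ is integral, that $\gcd(a,b,c,D)=1$, and that $(b^2-4ac)/D$ is an integer congruent to $0$ or $1$ modulo $4$. Then $\chi_D(Q):=\left(\frac Dr\right)$ for any $r$ that is prime to $D$ and represented by $Q$. In all other cases $\chi_D(Q):=0$. This is well defined and $\Gamma$-invariant \cite[Section I.2]{GKZ}. On integral forms it only depends on $Q$ modulo $4D$.

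If $Q$ has positive, non-square discriminant, then $C_Q$ denotes the geodesic in $\HH$ oriented from $\frac{-b-\sqrt{b^2-4ac}}{2a}$ to $\frac{-b+\sqrt{b^2-4ac}}{2a}$, and $\Gamma_Q$ denotes the stabilizer of $Q$. The following formula goes back to Hecke for coprime fundamental discriminants.

\begin{thm}[{\cite[Section 1.5]{AS}}]\label{thm:hecke}
Let $E>0$ be a rational number such that $|D|E$ is not a square. Then
\[
\sum_{Q}\chi_D(Q)\int_{\Gamma_Q\backslash C_Q}\mathcal E=12H(|D|)H(E),
\]
where $Q$ runs through the $\Gamma$-classes of integral forms of discriminant $|D|E$.
\end{thm}

If $-E$ is not a discriminant, then both sides vanish by our conventions.

\subsection{Holomorphic projection}
We use holomorphic projection in the following form (see \cite[Section IV.5]{GZ}, and \cite{IRR} for the vector-valued case).

\begin{thm}\label{thm:proj}
Let $G(\tau)=\sum_nc(n,v)q^n$ be smooth and transform with weight three under a representation of $\Gamma$ with finite image. If $G(\tau)=c_0+O(v^{-1/2})$ as $v\to\infty$, then
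\[
c_0+\sum_{n>0}(4\pi n)^2\int_0^\infty c(n,y)e^{-4\pi ny}y\,dy\;q^n
\]
is a holomorphic modular form of weight three for the same representation.
\end{thm}

\section{A Trace Formula for Iterated Integrals}\label{sec:trace}

In this section, $\nu\in\N$ and $\phi$ is any periodic, $\Q$-valued function. Implied constants may depend on $\nu$ and $\phi$. We study the kernel
\begin{equation}\label{eq:Omega}
\Omega_{\phi,\nu}(z_1,z_2):=\frac{8\nu^2}{\pi i}\sum_{M\in\M_{-\nu}}\frac{\phi(M)}{B_M(z_1,z_2)^3}.
\end{equation}
Zagier \cite{Zag2} derived the Eichler--Selberg trace formula by integrating such a kernel over the locus $z_2=-\bar z_1$. Integrals over products of two paths lead to the rational periods of Kohnen and Zagier \cite{KZ}. Here we integrate over a triangle.

\subsection{The kernel function}
For $\sigma,\sigma'\in\GL_2^+(\Q)$, a direct computation gives
\begin{equation}\label{eq:Btrans}
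j(\sigma,z_1)j(\sigma',z_2)B_M(\sigma z_1,\sigma'z_2)=\det(\sigma)B_{\sigma^{-1}M\sigma'}(z_1,z_2).
\end{equation}
By a change of variables in \eqref{eq:adm}, the $\Q$-vector space of admissible forms is stable under $\GL_2^+(\Q)^2$.

\begin{lem}\label{lem:adm}
The function $\Omega_{\phi,\nu}$ is an admissible element of $\mathcal S\otimes\mathcal S$.
\end{lem}

\begin{proof}
Let $N\ge3$ be a period of $\phi$. The set $\M_{-\nu}$ is a finite union of cosets $\Gamma(N)\epsilon\sigma$ with $\sigma\in\M_\nu$, and $\phi$ is constant on each. Since $B_\epsilon=z_1+z_2$, equation \eqref{eq:Btrans} shows that each coset contributes a rational multiple of $K|(1,\sigma)$, where $K$ is the kernel \eqref{eq:bergman}. It thus suffices to treat $K$.

For $K$, the integral in \eqref{eq:adm} equals $\sum_g\ell_1(g)\overline{\ell_2(g)}$ with period functionals $\ell_1$ and $\ell_2$. This is $\ell_1(R)$, where $R$ is the cusp form with $\ell_2=\langle\cdot,R\rangle$. Now $\re\langle g,R\rangle\in\Q$ for all $g\in S_\Q$. By Theorem~\ref{thm:ES} and the positivity of $\re\langle\cdot,\cdot\rangle$, this forces $R\in S_\Q$. Hence $\re\ell_1(R)\in\Q$.
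\end{proof}

Taking $\nu=1$ shows that the forms $\omega_{\phi,\sigma}$ are admissible. For any admissible $\Omega$ and cusps $x,y,y'$, we have
\begin{equation}\label{eq:additive}
\re I_\Omega(x,y')\equiv\re I_\Omega(x,y)+\re I_\Omega(y,y'),
\end{equation}
since the difference is $\re\int_y^{y'}\!\int_x^y\Omega(z_1,z_2)(z_1-z_2)dz_1dz_2$. A change of variables also gives
\begin{equation}\label{eq:equiv}
I_{\Omega|(\sigma,\sigma)}(x,y)=\det(\sigma)I_\Omega(\sigma x,\sigma y)\qquad\text{for }\sigma\in\GL_2^+(\Q).
\end{equation}

\subsection{The imaginary axis}
The next proposition is the analytic core of the paper.

\begin{prop}\label{prop:axis}
With $\Omega:=\Omega_{\phi,\nu}$ and $M=\pmat{a&b\\c&d}$, we have
\[
\re I_\Omega(0,\infty)\equiv\sum_{\substack{M\in\M_{-\nu}\\ bc>0}}\phi(M)\sgn(c)W_\nu(a+d).
\]
The series converges absolutely.
\end{prop}

\begin{proof}
If $M$ has trace $t$, then $(a-d)^2+4bc=t^2+4\nu$. So there are $O((1+|t|)^{3/2})$ such matrices with $bc>0$. Since $W_\nu(t)\ll(1+|t|)^{-3}$, the series converges absolutely.

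Termwise integration of \eqref{eq:Omega} over the triangle does not converge absolutely. We therefore first add $\int_0^{i\infty}\!\int_0^{i\infty}\Omega(z_1,z_2)z_2\,dz_1dz_2$, whose real part is rational by Lemma~\ref{lem:adm}. This gives $\re I_\Omega(0,\infty)\equiv J$, where
\[
J:=\re\Big(-i\int_0^\infty\!\!\int_0^\infty\Omega(iy_1,iy_2)\min\{y_1,y_2\}\,dy_1dy_2\Big).
\]
This integral converges absolutely because $\Omega\in\mathcal S\otimes\mathcal S$. We substitute $y_1=e^{u-w}$ and $y_2=e^{u+w}$. Then $B_M(iy_1,iy_2)=-e^u(X+iY)$ with
\[
X:=ce^u+be^{-u}\qquad\text{and}\qquad Y:=ae^w-de^{-w}.
\]
Hence
\begin{equation}\label{eq:J}
J=\int_\R e^{-|w|}\Phi(w)\,dw,\qquad\text{where}\quad
\Phi(w):=\frac{16\nu^2}\pi\int_\R\sum_{M\in\M_{-\nu}}\phi(M)\re\frac1{(X+iY)^3}\,du .
\end{equation}
We read both integrals as limits over symmetric intervals and split the sum into four families of matrices. Note that $\re(X+iY)^{-3}$ is odd in $X$.

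\smallskip\noindent(1) \emph{The matrices with $bc=0$.} Here $ad=-\nu$, so there are finitely many pairs $(a,d)$, and $|Y|=|a|e^w+|d|e^{-w}$. Fix such a pair. The term $b=c=0$ vanishes. For the terms with $b=0$ and $c\neq0$, let
\[
k(x):=\re\frac1{(x+iY)^3}\qquad\text{and}\qquad
\Psi(x):=\sum_{1\le c\le x}\big(\phi\pmat{a&0\\c&d}-\phi\pmat{a&0\\-c&d}\big).
\]
The summand of $\Psi$ is odd and periodic in $c$. So $\Psi$ is a periodic step function, and its mean value $\overline\Psi$ is rational. The integral of these terms over $u>-T$ equals $\int_0^\infty\Psi(e^Tx)k(x)\frac{dx}x$, and their integral over $u>T$ tends to zero as $T\to\infty$. Since $\frac{k(x)}x$ is integrable, the limit is
\[
\overline\Psi\int_0^\infty\frac{x^2-3Y^2}{(x^2+Y^2)^3}dx=-\frac{\pi\overline\Psi}{2|Y|^3}.
\]
Moreover,
\[
\int_\R\frac{e^{-|w|}}{|Y|^3}dw=\frac1{4\nu(|a|+|d|)} .
\]
So these terms contribute a rational number to $J$. The terms with $c=0$ and $b\ne0$ are treated in the same way after $u\mapsto-u$.

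\smallskip
The terms with $bc\neq0$ may be integrated over $u$ one by one. Indeed, we have
\[
X^2+Y^2=c^2e^{2u}+b^2e^{-2u}+a^2e^{2w}+d^2e^{-2w}+2\nu,
\]
so $\int_\R|X+iY|^{-3}du\ll_w(1+a^2+d^2)^{-5/4}$. Each pair $(a,d)$ occurs for $O((1+|ad|)^{1/8})$ pairs $(b,c)$, and the resulting series converges.

\smallskip\noindent(2) \emph{The matrices with $bc<0$.} The substitution $u\mapsto\log(-\frac bc)-u$ changes the sign of $X$. So these terms contribute zero.

\smallskip
Now suppose that $bc>0$. The substitution $s=ce^u-be^{-u}$ gives
\[
\int_\R\re\frac1{X+iY}\,du=\sgn(c)\int_\R\frac{ds}{s^2+4bc+Y^2}=\frac{\pi\sgn(c)}R,\qquad R:=\sqrt{4bc+Y^2}.
\]
Applying $-\frac12\partial_Y^2$, we find that $M$ contributes $8\nu^2\phi(M)\sgn(c)(R^2-3Y^2)R^{-5}$ to $\Phi(w)$. Put
\[
Z:=ae^w+de^{-w}\qquad\text{and}\qquad h_M(w):=W_\nu(Z).
\]
Then $Z'=Y$, $Y'=Z$, and $R^2=Z^2+4\nu$. For $Z\ne0$ we compute
\begin{equation}\label{eq:Wder}
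W_\nu(Z)-ZW_\nu'(Z)=\frac{16\nu^2}{R^3}\qquad\text{and}\qquad W_\nu''(Z)=\frac{48\nu^2}{R^5}.
\end{equation}
Away from the zeros of $Z$, the contribution of $M$ to $\Phi$ is therefore
\begin{equation}\label{eq:key}
\tfrac12\phi(M)\sgn(c)\,(h_M-h_M'').
\end{equation}
This also holds if $a=d=0$, where $h_M=2\sqrt\nu$. Note that $\frac12e^{-|w|}$ is the Green's function of $1-\partial_w^2$, and that $h_M(0)=W_\nu(a+d)$. It remains to control the kinks of $h_M$ and the boundary terms.

\smallskip\noindent(3) \emph{The matrices with $bc>0$ and $ad<0$.} There are finitely many, since $bc-ad=\nu$. The function $Z$ has a single zero $w_0$, where $h_M'$ jumps by $-8\sqrt{|ad|}$. We have $\sqrt{|ad|}e^{-|w_0|}=\min\{|a|,|d|\}$. Integrating by parts, $M$ contributes
\[
\phi(M)\sgn(c)\big(W_\nu(a+d)-4\min\{|a|,|d|\}\big)
\]
to $J$.

\smallskip\noindent(4) \emph{The matrices with $ad\ge0$.} Here $bc>0$, the function $h_M$ is smooth, and $|Y|\le|Z|$. So $h_M$, $h_M'$, and $h_M''$ are $O((1+|Z|)^{-3})$. As $Z^2\ge4ad$, each pair $(a,d)$ occurs for $O((1+|Z|)^{1/2})$ pairs $(b,c)$. Thus the series $h:=\sum_{ad\ge0}\phi(M)\sgn(c)h_M$ and its first two derivatives are dominated by
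\begin{equation}\label{eq:major}
\sum_{a,d\in\Z}\big(1+|a|e^w+|d|e^{-w}\big)^{-\frac52}.
\end{equation}
By \eqref{eq:key}, the contribution of this family to $J$ is the limit as $T\to\infty$ of
\[
\frac12\int_{-T}^Te^{-|w|}(h-h'')\,dw=h(0)-\frac{e^{-T}}2(h+h')(T)-\frac{e^{-T}}2(h-h')(-T).
\]
At $w=T$, the terms of \eqref{eq:major} with $a\neq0$ add up to $O(e^{-T/2})$. If $a=0$, then $bc=\nu$ and $Y=-Z$. By \eqref{eq:Wder}, the contribution of these terms to $e^{-T}(h+h')(T)$ is
\[
\sum_{bc=\nu}\sgn(c)\,e^{-T}\sum_{d\in\Z}\phi\pmat{0&b\\c&d}\frac{16\nu^2}{(d^2e^{-2T}+4\nu)^{3/2}} .
\]
For each $(b,c)$ this is a Riemann sum. It tends to $\sgn(c)$ times the mean value of $d\mapsto\phi\pmat{0&b\\c&d}$ times $\int_\R16\nu^2(Z^2+4\nu)^{-3/2}dZ=8\nu$, which is rational. The term at $-T$ is treated in the same way with $a$ and $d$ exchanged. So this family contributes $h(0)$ modulo $\Q$.

Adding the four contributions proves the proposition.
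\end{proof}

\subsection{Arbitrary cusps}
For $M\in\M^*_{-\nu}$, the form $Q_M$ has a well-defined, nonzero sign at each point of $\PP^1(\Q)$. We set
\begin{equation}\label{eq:iota}
\iota_M(x,y):=\tfrac12\big(\sgn Q_M(y)-\sgn Q_M(x)\big).
\end{equation}
We can now prove the trace formula.

\begin{thm}\label{thm:trace}
For all $x,y\in\PP^1(\Q)$ we have, with absolute convergence,
\[
\re I_{\Omega_{\phi,\nu}}(x,y)\equiv\sum_{M\in\M^*_{-\nu}}\phi(M)\,\iota_M(x,y)\,W_\nu(\tr M).
\]
\end{thm}

\begin{proof}
There are only finitely many $t$ for which $t^2+4\nu$ is a square. For these, $W_\nu(t)$ is rational and only finitely many matrices of trace $t$ have $bc>0$. Since $\iota_M(0,\infty)=\frac12(\sgn(c)+\sgn(b))$, the case $(x,y)=(0,\infty)$ is Proposition~\ref{prop:axis}.

Let $\gamma\in\Gamma$. By \eqref{eq:Btrans}, the form $\Omega_{\phi,\nu}|(\gamma,\gamma)$ is the kernel attached to $M\mapsto\phi(\gamma M\gamma^{-1})$, and $Q_{\gamma^{-1}M\gamma}=Q_M\circ\gamma$. With \eqref{eq:equiv}, this gives the case $(x,y)=(\gamma0,\gamma\infty)$. Any two cusps are joined by a finite chain of such pairs. Both sides are additive along chains by \eqref{eq:additive} and \eqref{eq:iota}.
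\end{proof}

\section{Regulators of Flach Elements}\label{sec:flach}

We normalize intersection numbers so that a path crossing $\gamma$ from right to left meets $\gamma$ with sign $+1$. For every closed path $C$ in $\Gamma'\backslash\HH$ we then have
\begin{equation}\label{eq:dual}
\gamma_U\cdot C=\frac1{2\pi i}\int_Cd\log U .
\end{equation}
By Poincar\'e duality, this determines $\gamma_U\in H_1(X_{\Gamma'},\text{cusps};\Q)$. For constant $U$ we have $\gamma_U=0$.

\begin{lem}\label{lem:reg}
The regulator \eqref{eq:reg} is well defined and $\Q$-linear in $\Omega$. For modular units $U,V$ and $\sigma\in\GL_2^+(\Q)$, we have
\[
\reg(UV,\Omega)=\reg(U,\Omega)+\reg(V,\Omega)\qquad\text{and}\qquad\reg\big(U\circ\sigma,\Omega|(\sigma,\sigma)\big)=\det(\sigma)\reg(U,\Omega).
\]
\end{lem}

\begin{proof}
By \cite{Mani}, the space $H_1(X_{\Gamma'},\text{cusps};\Q)$ is generated by the symbols $\{x,y\}$, subject only to additivity and $\Gamma'$-invariance. By \eqref{eq:additive} and \eqref{eq:equiv}, the map $\{x,y\}\mapsto\re I_\Omega(x,y)\in\R/\Q$ respects these relations. A covering of degree $e$ pushes $\gamma_U$ forward to $e\gamma_U$, so \eqref{eq:reg} does not depend on $\Gamma'$. The first identity follows from \eqref{eq:dual}. For the second, choose $\Gamma'$ so small that $\sigma^{-1}\Gamma'\sigma\subset\Gamma$. Then $\sigma$ induces an isomorphism of modular curves of equal volume that takes $\gamma_{U\circ\sigma}$ to $\gamma_U$, and we apply \eqref{eq:equiv}.
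\end{proof}

Class numbers enter through the following proposition. The key point is that $U_\sigma$ is a quotient of two values of $\Delta$, whose windings along the relevant geodesics are opposite and therefore add up.

\begin{prop}\label{prop:flach}
Let $D<0$ be a fundamental discriminant, let $f,\nu\in\N$, and let $\psi:\Z\to\Q$ be periodic. For $\phi(M):=\psi(\tr M)\chi_D(Q_M/f)$ we have
\[
\Reg_\phi(\nu)\equiv24H(|D|)\sum_{t\in\Z}\psi(t)W_\nu(t)H\Big(\frac{t^2+4\nu}{|D|f^2}\Big).
\]
\end{prop}

\begin{proof}
The function $\phi$ is periodic and invariant under conjugation by $\Gamma$. Let $N\ge3$ be a period of $\phi$ that is divisible by $\nu$. Put $\Gamma':=\Gamma(N)$ and $e:=[\Gamma:\pm\Gamma']$. The set $\M_{-\nu}$ is the disjoint union of the sets $\M_{-1}\sigma$ for $\sigma\in\Gamma\backslash\M_\nu$, and each of these is cut out by congruences modulo $\nu$. Let $\phi_\sigma$ be the product of $\phi$ with the indicator function of these congruences. By \eqref{eq:Btrans},
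\begin{equation}\label{eq:omegaOmega}
\omega_{\phi,\sigma}|(1,\sigma)=\Omega_{\phi_\sigma,\nu}.
\end{equation}
In particular, this form only depends on the coset $\Gamma\sigma$. Both it and $U_\sigma$ are fixed by $\Gamma'$. Writing $\gamma_{U_\sigma}=\sum_jn_j\{x_j,y_j\}$, Theorem~\ref{thm:trace} gives
\begin{equation}\label{eq:step}
e\reg(U_\sigma,\Omega_{\phi_\sigma,\nu})\equiv\sum_{M\in\M^*_{-\nu}\cap\M_{-1}\sigma}\phi(M)W_\nu(\tr M)\sum_jn_j\iota_M(x_j,y_j).
\end{equation}

We group the matrices in \eqref{eq:step} into $\Gamma'$-conjugacy classes. The conjugates of $M$ correspond bijectively to the lifts to $\HH$ of the closed geodesic $c_M:=\Gamma'_{Q_M}\backslash C_{Q_M}$. We have $\iota_M(x,y)=-\{x,y\}\cdot C_{Q_M}$. It suffices to check this for $(x,y)=(0,\infty)$, where $C_{Q_M}$ crosses the imaginary axis from left to right if $b,c>0$, from right to left if $b,c<0$, and not at all otherwise. So the inner sum in \eqref{eq:step}, summed over the class of $M$, equals $-\gamma_{U_\sigma}\cdot c_M$.

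Since $2\pi iE_2^*(z)dz=\partial\log(\im(z)^{12}|\Delta(z)|^2)$, we have $\frac1{2\pi i}d\log U_\sigma=\sigma^*(E_2^*dz)-E_2^*dz$. Taking real parts in \eqref{eq:dual}, we obtain
\[
-\gamma_{U_\sigma}\cdot c_M=\int_{c_M}(\mathcal E-\sigma^*\mathcal E).
\]
Let matrices $\delta$ of negative determinant act on $\HH$ by $z\mapsto\delta\bar z$. From $E_2^*(-\bar z)=\overline{E_2^*(z)}$ we get $\delta^*\mathcal E=-\mathcal E$ for $\delta\in\M_{-1}$. As $M\in\M_{-1}\sigma$, it follows that $\sigma^*\mathcal E=-M^*\mathcal E$. Now $M$ fixes both endpoints of $C_{Q_M}$, so it acts on this geodesic by a translation. Hence $\int_{c_M}M^*\mathcal E=\int_{c_M}\mathcal E$, and
\[
-\gamma_{U_\sigma}\cdot c_M=2\int_{c_M}\mathcal E .
\]

We insert this into \eqref{eq:step} and sum over $\sigma$. The geodesics $c_M$ for the $\Gamma'$-classes within one $\Gamma$-class cover $\Gamma_{Q_M}\backslash C_{Q_M}$ with total degree $e$. Therefore
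\[
\Reg_\phi(\nu)\equiv2\sum_{M}\psi(\tr M)W_\nu(\tr M)\chi_D\Big(\frac{Q_M}f\Big)\int_{\Gamma_{Q_M}\backslash C_{Q_M}}\mathcal E,
\]
where $M$ runs through the $\Gamma$-conjugacy classes in $\M^*_{-\nu}$. For fixed $t$, the map $M\mapsto Q_M$ is a $\Gamma$-equivariant bijection from the matrices of trace $t$ in $\M_{-\nu}$ to the integral forms of discriminant $t^2+4\nu$. Theorem~\ref{thm:hecke}, applied to the forms $Q_M/f$, now gives the claimed series without the terms for which $t^2+4\nu$ is a square. These terms are rational and finite in number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $\nu:=4|D|m_2n=\kappa^2m_1n$ is a positive integer. For each $d\mid m_2$, we apply Proposition~\ref{prop:flach} with $f=2d$ and $\psi(t)=\theta_{m_1,\mu_1}(\frac t\kappa)$. For $t=\kappa r$ we have
\[
W_\nu(t)=\kappa W_{m_1n}(r)\qquad\text{and}\qquad\frac{t^2+4\nu}{4|D|d^2}=\frac{m_2(r^2+4m_1n)}{m_1d^2}.
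\]
Since $\Reg_\phi$ is $\Q$-linear in $\phi$, comparing with \eqref{eq:A} gives the theorem.
\end{proof}

\section{Hecke Relations in Index $(1,1)$}\label{sec:gauss}

In this section we prove Corollary~\ref{cor:gauss}. We write $\chi:=\left(\frac{-4}\cdot\right)$ and
\[
\phi(M):=\cos\big(\tfrac\pi2\tr M\big)\chi_{-4}(Q_M).
\]
Proposition~\ref{prop:flach} with $D=-4$, $f=1$, and $t=2r$ shows that
\begin{equation}\label{eq:betaReg}
\beta(k)\equiv\tfrac34\Reg_\phi(k)\qquad\text{if }k\equiv3\pmod4 .
\end{equation}

Recall that $S_3(\Gamma(4))$ is spanned by $\eta^6$. We have $\eta^6|\gamma=\upsilon(\gamma)\eta^6$ for $\gamma\in\Gamma$, where $\upsilon$ is the character of $\SL_2(\Z/4\Z)$ that takes the value $i$ at both $T:=\pmat{1&1\\0&1}$ and $S:=\pmat{0&-1\\1&0}$. For odd $k$, let $\mathcal R_k$ be a set of representatives of $\Gamma\backslash\M_k$ that are congruent to $\pmat{k&0\\0&1}$ modulo $4$. They are unique up to $\Gamma(4)$. Classical Hecke theory gives
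\begin{equation}\label{eq:eigen}
\sum_{\sigma\in\mathcal R_k}\eta^6|\sigma=\lambda(k)\eta^6\qquad\text{and}\qquad\lambda(p)\lambda(k)=\lambda(pk)+\chi(p)p^2\lambda\big(\tfrac kp\big)
\end{equation}
for odd primes $p$. Here and below, terms with a non-integral argument are zero. Also, $\lambda(k)=0$ unless $k\equiv1\pmod4$.

\begin{lem}\label{lem:eta}
If $k\equiv3\pmod4$ and $\sigma\in\mathcal R_k$, then
\[
\omega_{\phi,\sigma}(z_1,z_2)=\omega(z_1,z_2):=-2i\,\frac{\eta(z_1)^6\eta(z_2)^6}{\|\eta^6\|^2}.
\]
\end{lem}

\begin{proof}
We first show that $\phi(M)=\im\upsilon(M)$ if $\det M\equiv1\pmod4$. Both sides are invariant under conjugation by $\Gamma$, and both vanish if $M$ is the identity modulo $2$. Conjugating by $S$ if necessary, we may thus assume that $c$ is odd. Then $M\equiv T^{ac}S^cT^{dc}\pmod4$, so
\[
\im\upsilon(M)=\im\big(i^{c(a+d+1)}\big)=\chi(c)\cos\big(\tfrac\pi2\tr M\big)=\phi(M).
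\]
Since $\epsilon\sigma$ is the identity modulo $4$, it follows that
\[
\omega_{\phi,\sigma}=\frac8{\pi i}\sum_{\gamma\in\Gamma}\frac{\im\overline{\upsilon(\gamma)}}{j(\gamma,z_1)^3(\gamma z_1+z_2)^3}
=2\,\frac{\eta(z_1)^6\eta(z_2)^6}{24\|\eta^6\|^2}\sum_{\gamma\in\SL_2(\Z/4\Z)}\upsilon(\gamma)\im\overline{\upsilon(\gamma)} .
\]
Here we used \eqref{eq:bergman} and $[\Gamma:\pm\Gamma(4)]=24$. The last sum is $\frac{48}{2i}$, because $\upsilon^2\ne1$.
\end{proof}

For every odd $k$ we now put
\[
\rho(k):=\sum_{\sigma\in\mathcal R_k}\reg\big(U_\sigma,\omega|(1,\sigma)\big).
\]
These numbers obey a Leibniz rule. The idea that Flach classes define a derivation of the Hecke algebra is due to Mazur and was developed in Galois cohomology by Weston \cite{Wes}. See also \cite{DP} for the relation to generalized eigenforms modulo $p$.

\begin{lem}\label{lem:leibniz}
For odd $k$ and odd primes $p$, we have
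\[
\rho(pk)+\chi(p)p^2\rho\big(\tfrac kp\big)=\lambda(p)\rho(k)+\lambda(k)\rho(p).
\]
\end{lem}

\begin{proof}
The matrices in $\M_p$ that are congruent to $\pmat{p&0\\0&1}$ modulo $4$ form a single double coset of $\Gamma(4)$, with $p+1$ cosets on each side. So we may choose $\mathcal R_p$ to represent both its left and its right cosets. Then the matrices $\chi(p)p\alpha^{-1}$ for $\alpha\in\mathcal R_p$ are another valid choice of $\mathcal R_p$. We evaluate
\[
\Sigma:=\sum_{\sigma\in\mathcal R_k}\sum_{\alpha\in\mathcal R_p}\reg\big(U_{\sigma\alpha},\omega|(1,\sigma\alpha)\big)
\]
in two ways.

Up to $\Gamma(4)$, the products $\sigma\alpha$ run once through $\mathcal R_{pk}$ and, if $p\mid k$, another $p$ times through $\chi(p)p\mathcal R_{k/p}$. A scalar matrix $s$ acts on $\mathcal S$ as multiplication by $s$, and it changes $U_\sigma$ by a constant. So $\Sigma$ equals the left-hand side of the lemma.

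On the other hand, $U_{\sigma\alpha}=(U_\sigma\circ\alpha)U_\alpha$. By Lemma~\ref{lem:reg}, the summand of $\Sigma$ equals
\[
\reg\big(U_\sigma,\omega|(p\alpha^{-1},\sigma)\big)+\reg\big(U_\alpha,\omega|(1,\sigma\alpha)\big).
\]
We sum the first term over $\alpha$ and the second over $\sigma$, using \eqref{eq:eigen}. This gives $\Sigma=\chi(p)\lambda(p)\rho(k)+\lambda(k)\rho(p)$. Finally, $\chi(p)\lambda(p)=\lambda(p)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
By \eqref{eq:betaReg} and Lemma~\ref{lem:eta}, we have $\beta(k)\equiv\frac34\rho(k)$ if $k\equiv3\pmod4$. We claim that Lemma~\ref{lem:leibniz} holds with $\beta$ in place of $\rho$. If $pk\equiv1\pmod4$, then all terms vanish. If $pk\equiv3\pmod4$, then the only value of $\rho$ at an argument congruent to $1$ modulo $4$ is multiplied by zero. This proves the claim.

Together with \eqref{eq:eigen}, the claim says that $\widetilde\lambda:=\lambda+\varepsilon\beta$ satisfies
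\[
\widetilde\lambda(p)\widetilde\lambda(k)=\widetilde\lambda(pk)+\chi(p)p^2\widetilde\lambda\big(\tfrac kp\big).
\]
Hence, as formal Dirichlet series, $\sum_k\widetilde\lambda(k)k^{-s}=\prod_{p\neq2}(1-\widetilde\lambda(p)p^{-s}+\chi(p)p^{2-2s})^{-1}$. The coefficient of $\varepsilon$ gives
\[
\sum_{k\ge1}\frac{\beta(k)}{k^s}\equiv\sum_{k\ge1}\frac{\lambda(k)}{k^s}\sum_{p\equiv3\ (\mathrm{mod}\ 4)}\frac{\beta(p)p^{-s}}{1-p^{2-2s}} .
\]
For $p\equiv3\pmod4$ we have $\lambda(p^{2j})=p^{2j}$ and $\lambda(p^{2j+1})=0$. This yields \eqref{eq:factor} and the final assertion.
\end{proof}

\begin{rem}
To obtain \eqref{eq:beta3}, note that $\Gamma$ permutes the four cosets in $\Gamma\backslash\M_3$ transitively. By \eqref{eq:omegaOmega} and Lemma~\ref{lem:reg}, they contribute equally to $\Reg_\phi(3)$. For $\sigma=\pmat{3&0\\0&1}$ we may take $\Gamma'=\Gamma_0(3)$, which has index four. The curve $X_0(3)$ has genus zero and two cusps, and $\Delta(3z)/\Delta(z)$ has a double zero at $\infty$. So $\gamma_{U_\sigma}=-2\{0,\infty\}$, and \eqref{eq:beta3} follows from \eqref{eq:betaReg} and Lemma~\ref{lem:eta}.
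\end{rem}

\section{A Finite Formula for Rank Three Vafa--Witten Invariants}\label{sec:VW}

In this section we prove Theorem~\ref{thm:VW}. We first reduce each coefficient of $h_{3,\mu}$ to a single series of the type \eqref{eq:A}. We then evaluate this series in hyperbolic three-space.

\subsection{Reduction to a single series}
Holomorphic projection has been used to evaluate infinite convolution sums in other settings, for example for divisor functions in \cite{FKR}.

\begin{lem}\label{lem:single}
For $\mu\in\Z/3\Z$ we have
\[
h_{3,\mu}(\tau)=\frac19\Theta^{[E_6]}_\mu(\tau)-\frac94\sum_{\substack{n\in\Z-\frac{\mu^2}3\\ n>0}}\ \sum_{r\equiv\mu\ (\mathrm{mod}\ 3)}W_{3n}(r)H\Big(4n+\frac{r^2}3\Big)q^n .
\]
\end{lem}

\begin{proof}
With $j$ running through $\Z/2\Z$, we put
\[
P:=\sum_jf_{1,j}f_{3,2\mu+3j},\qquad G_1:=\sum_{j,n}A_{(1,3),(j,2\mu+3j)}(n)q^n,\qquad G_2:=\sum_{j,n}A_{(3,1),(2\mu+3j,j)}(n)q^n .
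\]
We use three facts from \cite[Section 8]{BN}. First,
\begin{equation}\label{eq:BN}
h_{3,\mu}=\tfrac18(P+G_1-G_2)-\tfrac1{72}\Theta^{[E_6]}_\mu .
\end{equation}
Second, as a vector in $\mu$, the function $\widehat P:=\sum_j\widehat f_{1,j}\widehat f_{3,2\mu+3j}$ transforms with weight three under the dual Weil representation of $A_2$. Third, the holomorphic modular forms of this type are the multiples of $(\Theta^{[E_6]}_\mu)_\mu$.

By \eqref{eq:fhat}, the function $\widehat P$ satisfies the hypotheses of Theorem~\ref{thm:proj}, and $c_0$ is the constant term of $\Theta^{[E_6]}_\mu$. So its holomorphic projection is $\Theta^{[E_6]}_\mu$. The product of the two non-holomorphic parts only involves exponents $n\le0$. For the mixed terms, we substitute $x=2y/s$ and integrate over $y$ first, which gives
\[
(4\pi n)^2\int_0^\infty ye^{-4\pi ny}\int_{2y}^\infty e^{-\frac{\pi r^2x}{2m}}x^{-\frac32}dx\,dy=\frac{\pi n^2}{\sqrt2}\int_0^1\frac{s\,ds}{\big(ns+\frac{r^2}{4m}\big)^{3/2}}=\frac\pi{\sqrt{2m}}W_{mn}(r).
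\]
For $n>0$ all mixed terms have the same sign, so we may integrate termwise. Comparing with \eqref{eq:A}, we obtain $P+G_1+G_2=\Theta^{[E_6]}_\mu$. With \eqref{eq:BN}, this gives $h_{3,\mu}=\frac19\Theta^{[E_6]}_\mu-\frac14G_2$. The lemma follows, since $\sum_j\theta_{3,2\mu+3j}(r)$ is the number of signs for which $r\equiv\pm\mu\pmod3$.
\end{proof}

\subsection{A sum over the roots of a reflection group}
Fix $n>0$. The quadratic form $e_2$ on $\R^4$ has signature $(1,3)$. So
\[
\mathfrak H:=\{\vx\in\R^4:e_2(\vx)=n,\ e_1(\vx)>0\}
\]
is a model of hyperbolic three-space, which we scale to have curvature $-1$. Let $s_j$ be the reflection that sends $x_j$ to $-x_j$ and $x_k$ to $x_k+x_j$ for $k\ne j$. These four reflections preserve $e_2$. They generate the Coxeter group $\mathcal W$ of the regular ideal tetrahedron
\[
\mathcal C:=\{\vx\in\mathfrak H:x_1,\dots,x_4\ge0\},
\]
whose dihedral angles are $\frac\pi3$.

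We recall some standard facts (see \cite[Chapters 5 and 6]{Hum}). Every $\mathcal W$-orbit in $\mathfrak H$ meets $\mathcal C$ exactly once, and the stabilizer of $\vx\in\mathcal C$ is the symmetric group of order $(z(\vx)+1)!$. The \emph{roots} are the $\mathcal W$-translates of the linear forms $x_j$, and their zero sets form a locally finite family of planes in $\mathfrak H$. A root $\alpha$ is \emph{positive} if $\alpha\ge0$ on $\mathcal C$. The reflection $s_j$ permutes the positive roots other than $x_j$.

The next lemma is an instance of a known phenomenon: certain Green's functions on hyperbolic space are piecewise polynomial \cite{Bor,Bru}. Their traces over special points were recently studied in \cite{AFHI}. We give a direct proof of the case that we need.

\begin{lem}\label{lem:roots}
For $\vx\in\mathcal C$ we have $\sum_{\alpha>0}W_{3n}(3\alpha(\vx))=12e_1(\vx)$.
\end{lem}

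\begin{proof}
With $y_j:=x_j+\frac{x_4}2$, we have
\begin{equation}\label{eq:split}
e_2(\vx)=e_2(y_1,y_2,y_3)-\tfrac34x_4^2 .
\end{equation}
Hence $3\alpha=2\sqrt{3n}\sinh(s)$, where $s$ is the signed distance to the plane $\alpha=0$. Thus
\[
W_{3n}(3\alpha)=2\sqrt{3n}\,\frac{e^{-2|s|}}{\cosh(s)}\qquad\text{and}\qquad
g_\alpha:=W_{3n}(3\alpha)-12\min\{\alpha,0\}=2\sqrt{3n}\,\frac{\cosh(2s)}{\cosh(s)}-6\alpha .
\]
On functions of $s$, the Laplacian of $\mathfrak H$ is $\partial_s^2+2\tanh(s)\partial_s$. So $g_\alpha$ is a positive eigenfunction with eigenvalue $3$. Linear functions on $\mathfrak H$ have the same eigenvalue.

The function $G:=\sum_{\alpha>0}W_{3n}(3\alpha)$ is $\mathcal W$-invariant. It is integrable on $\mathcal C$, because unfolding bounds its integral by a constant times the area of $\partial\mathcal C$ times $\int_\R e^{-2|s|}\cosh(s)ds$. Next, the locally finite sum
\[
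L:=e_1+\sum_{\alpha>0}\min\{\alpha,0\}
\]
is $\mathcal W$-invariant, since $e_1\circ s_j=e_1+x_j$. It equals $e_1$ on $\mathcal C$. It is also integrable on $\mathcal C$: in upper half-space coordinates at a vertex, it grows at most linearly in the height $t$, while the volume element is $t^{-3}dt$ times Euclidean area.

Now consider
\[
g:=G-12L=\sum_{\alpha>0}g_\alpha-12e_1 .
\]
The series converges almost everywhere, hence locally uniformly by Harnack's inequality. So $g$ is a $\mathcal W$-invariant eigenfunction with eigenvalue $3$ that is integrable on $\mathcal C$. Its average over the sphere of radius one around $\vx$ is therefore $\cosh(1)g(\vx)$. Averaging over spheres does not increase the $L^1$-norm on $\mathcal W\backslash\mathfrak H$. Since $\cosh(1)>1$, we conclude that $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VW}]
Fix a positive $n\in\Z-\frac{\mu^2}3$. Let $\mathbf 1_\mu(\vx)$ be the number of signs for which $\vx\in(\Z\pm\frac\mu3)^4$. This function is $\mathcal W$-invariant. By Lemma~\ref{lem:single}, we have to show that
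\begin{equation}\label{eq:goal}
\mathcal T:=\sum_{\vx\in\mathcal C}\frac{\mathbf 1_\mu(\vx)e_1(\vx)}{(z(\vx)+1)!}=\sum_{r\equiv\mu\ (\mathrm{mod}\ 3)}W_{3n}(r)H\Big(4n+\frac{r^2}3\Big).
\end{equation}

Consider the pairs $(\vx,\alpha)$ of a point of $\mathfrak H$ and a root. Let $\bm p$ be the foot of the perpendicular from $\vx$ to the plane $\alpha=0$. The stabilizer of $\bm p$ has order $2$ or $6$, and it acts simply transitively on the roots that vanish at $\bm p$. So $\mathcal W$ acts freely on the pairs, and Lemma~\ref{lem:roots} gives
\[
24\mathcal T=\sum_{(\vx,\alpha)\ \mathrm{mod}\ \mathcal W}\mathbf 1_\mu(\vx)W_{3n}(3\alpha(\vx)).
\]
Moreover, each orbit contains exactly $z(\bm p)$ pairs with $\bm p\in\mathcal C$ and $\alpha\in\{x_1,\dots,x_4\}$. For $\alpha=x_4$, the point $\bm p$ is a positive multiple of $(y_1,y_2,y_3,0)$, with $\bm y$ as in \eqref{eq:split}. Put $r:=3x_4$. Then $\vx\in(\Z\pm\frac\mu3)^4$ if and only if $r\equiv\pm\mu\pmod3$ and $\bm y\in(\Z+\frac r2)^3$. Using the symmetry in the four coordinates, we obtain
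\[
24\mathcal T=4\sum_\pm\sum_{r\equiv\pm\mu\ (\mathrm{mod}\ 3)}W_{3n}(r)\sum_{\substack{\bm y\in(\Z+\frac r2)^3,\ y_j\ge0\\ 4e_2(\bm y)=E}}\frac1{1+z(\bm y)},\qquad E:=4n+\frac{r^2}3 .
\]

The integer $E$ has the same parity as $r$. So $\bm y\mapsto[y_1+y_3,2y_3,y_2+y_3]$ identifies the vectors in the inner sum with the positive definite integral forms of discriminant $-E$ whose root lies in the ideal triangle with vertices $-1$, $0$, and $\infty$. Roots on the boundary are counted with weight $\frac12$. The $\Gamma$-translates of this triangle tile $\HH$, and its stabilizer in $\Gamma/\{\pm1\}$ has order three. Hence the inner sum is $3H(E)$, which proves \eqref{eq:goal}.

For $\mu=0$, we may replace $e_1(\vx)$ by $4x_1$ by symmetry. This gives
\[
F=\sum_{\substack{\vx\in\N_0^4\\ e_2(\vx)>0}}\frac{2x_1}{(z(\vx)+1)!}q^{e_2(\vx)}.
\]
Separating the terms with $z(\vx)=2$, $1$, and $0$ yields \eqref{eq:F}.
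\end{proof}

\appendix
\section{Numerical Checks}

The table evaluates Theorem~\ref{thm:VW} for $\mu=1$. The last column agrees with the expansion of $h_{3,\pm1}$ from \cite{Man} that is recorded in \cite[Section 1]{BN}.
\[
\begin{array}{c|l|c|c|c}
n&3\vx\ \text{up to order}&\sum e_1(\vx)&[q^n]\,\frac19\Theta^{[E_6]}_1&[q^n]\,h_{3,1}\\ \hline
2/3&(1,1,1,1)&4/3&3&0\\
5/3&(4,1,1,1)&28/3&24&3\\
8/3&(7,1,1,1),\ (2,2,2,2)&16&51&15\\
11/3&(10,1,1,1),\ (4,4,1,1)&112/3&120&36\\
14/3&(13,1,1,1),\ (5,2,2,2)&36&150&69\\
17/3&(16,1,1,1),\ (7,4,1,1)&232/3&288&114
\end{array}
\]
For $\mu=0$ and $1\le n\le8$, formula \eqref{eq:F} gives the coefficients $1$, $3$, $4+3$, $7$, $6+12$, $12+2$, $8+15$, and $15+15$. These agree with Manschot's expansion of $F$.

\begin{thebibliography}{99}

\bibitem{AFHI} C. Alfes, J. Funke, S. Herrero, and \"O. Imamo\u{g}lu, \emph{Traces of Green's functions on $\mathbb H^q$ over point-hypersurface pairs}, arXiv:2610.32825.

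\bibitem{AS} C. Alfes-Neumann and M. Schwagenscheidt, \emph{Shintani theta lifts of harmonic Maass forms}, Trans. Amer. Math. Soc. \textbf{374} (2021), arXiv:1712.04491.

\bibitem{Bei} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. \textbf{30} (1985).

\bibitem{Bor} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998).

\bibitem{BN} K. Bringmann and C. Nazaroglu, \emph{Depth two mock modularity by Eisenstein series coupling}, arXiv:2607.00643.

\bibitem{Bru} J. Bruinier, \emph{Borcherds products on $\mathrm O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. \textbf{1780}, Springer, 2002.

\bibitem{BC} F. Brunault and M. Chida, \emph{Regulators for Rankin--Selberg products of modular forms}, arXiv:1503.04626.

\bibitem{CDKL} X. Chen, C. Doran, M. Kerr, and J. Lewis, \emph{Normal functions, Picard--Fuchs equations, and elliptic fibrations on K3 surfaces}, arXiv:1108.2223.

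\bibitem{Col} E. Colombo, \emph{The mixed Hodge structure on the fundamental group of hyperelliptic curves and higher cycles}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem{DP} H. Darmon and A. Pozzi, \emph{Flach classes and generalised Hecke eigenvalues}, in: Elliptic curves and modular forms in arithmetic geometry, Springer Proc. Math. Stat. \textbf{527}.

\bibitem{Elk} R. Elkik, \emph{Le th\'eor\`eme de Manin--Drinfeld}, Ast\'erisque \textbf{183} (1990).

\bibitem{FKR} K. Fedosova, K. Klinger-Logan, and D. Radchenko, \emph{Convolution identities for divisor sums and modular forms}, arXiv:2312.00722.

\bibitem{Fla} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. \textbf{109} (1992).

\bibitem{GKZ} B. Gross, W. Kohnen, and D. Zagier, \emph{Heegner points and derivatives of $L$-series. II}, Math. Ann. \textbf{278} (1987).

\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

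\bibitem{Hum} J. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{IRR} \"O. Imamo\u{g}lu, M. Raum, and O. Richter, \emph{Holomorphic projections and Ramanujan's mock theta functions}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014).

\bibitem{Kly} A. Klyachko, \emph{Moduli of vector bundles and numbers of classes}, Funct. Anal. Appl. \textbf{25} (1991).

\bibitem{KZ} W. Kohnen and D. Zagier, \emph{Modular forms with rational periods}, in: Modular forms (Durham, 1983), Ellis Horwood, 1984.

\bibitem{Koo} M. Kool, \emph{Euler characteristics of moduli spaces of torsion free sheaves on toric surfaces}, arXiv:0906.3393.

\bibitem{KRY} S. Kudla, M. Rapoport, and T. Yang, \emph{On the derivative of an Eisenstein series of weight one}, Int. Math. Res. Not. (1999).

\bibitem{Lev} M. Levine, \emph{Localization on singular varieties}, Invent. Math. \textbf{91} (1988).

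\bibitem{Ma} S. Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643.

\bibitem{Mani} Yu. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972).

\bibitem{Man} J. Manschot, \emph{Vafa--Witten theory and iterated integrals of modular forms}, Comm. Math. Phys. \textbf{371} (2019), arXiv:1709.10098.

\bibitem{Mil} S. Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. \textbf{67} (1992).

\bibitem{Shi} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem{Sre} R. Sreekantan, \emph{Algebraic cycles and values of Green's functions -- products of elliptic curves}, with an appendix by K. Sampath, arXiv:2502.04608.

\bibitem{Wei} T. Weist, \emph{Torus fixed points of moduli spaces of stable bundles of rank three}, arXiv:0903.0723.

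\bibitem{Wes} T. Weston, \emph{Algebraic cycles, modular forms and Euler systems}, J. Reine Angew. Math. \textbf{543} (2002).

\bibitem{Zag} D. Zagier, \emph{Nombres de classes et formes modulaires de poids $3/2$}, C. R. Acad. Sci. Paris \textbf{281} (1975).

\bibitem{Zag2} D. Zagier, \emph{The Eichler--Selberg trace formula on $\SL_2(\Z)$}, appendix to: S. Lang, Introduction to modular forms, Springer, 1976.

\end{thebibliography}

\end{document}
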